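\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ML}{\mathcal{ML}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\tF}{\widetilde F}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\hor}{hor}
\DeclareMathOperator{\ver}{ver}
\DeclareMathOperator{\tr}{tr}

\title[The flex locus and the Weil--Petersson metric]{The flex locus, projective structures, and Weil--Petersson totally geodesic subvarieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the flex locus of McMullen, Mukamel and Wright, an algebraic surface in the moduli space of tori with three punctures, is totally geodesic for the Weil--Petersson metric.
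Thus a subvariety of moduli space can be totally geodesic for both the Teichm\"uller and the Weil--Petersson metric without coming from a covering construction.
This settles two questions of McMullen and Serv\'an.
We also show that the flex locus is defined by the equality of the hyperbolic lengths of three simple closed geodesics.
\end{abstract}

\maketitle

\section{Introduction}

A subvariety of the moduli space $M_{g,n}$ is totally geodesic for a metric if each irreducible component of its preimage in Teichm\"uller space is a complex submanifold which contains the geodesic through any two of its points.
The two metrics of main interest are those of Teichm\"uller and of Weil--Petersson.
Pulling back complex structures by a finite branched covering is called a covering construction.
Finite unbranched coverings of punctured surfaces give subvarieties which are totally geodesic for both metrics.

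For the Teichm\"uller metric there are other examples.
The Teichm\"uller curves of Veech \cite{Vee89} were the first.
McMullen, Mukamel and Wright \cite{MMW17} found a surface $F\subset M_{1,3}$, the flex locus, and two more surfaces were found in \cite{EMMW20}.
Jia \cite{Jia26} showed that all examples of dimension at least three are covering constructions.

Less is known for the Weil--Petersson metric.
Serv\'an \cite{Ser25} proved that its totally geodesic subvarieties are locally rigid.
Hu and Zuo \cite{HZ26} proved a finiteness theorem in dimension one, by attaching coverings of tori to such curves.
Serv\'an notes that all known examples are covering constructions, and he poses the following questions, which were suggested by McMullen \cite[Questions 1.5, 1.9, 1.10]{Ser25}.
Is there a Weil--Petersson totally geodesic subvariety which is not a covering construction?
Are the surfaces of \cite{MMW17} and \cite{EMMW20} such examples?
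Must a subvariety which is totally geodesic for both metrics be a covering construction?

We prove that {\it the flex locus is totally geodesic for the Weil--Petersson metric} (Theorem \ref{main}).
So the answer to the first question is yes, and the answer to the last is no.
We do not treat the two surfaces of \cite{EMMW20}.
The proof also describes $F$ in hyperbolic terms.
A torus with three cusps belongs to $F$ exactly when some simple closed geodesic cuts off a disk which contains the three cusps and has a rotation of order three.

One step of the method resembles the work of Shinomiya \cite{Shi12} on holomorphic sections of families over Teichm\"uller curves.
He lifts a section to a fiber space over Teichm\"uller space and squeezes it between two distance decreasing maps for the Kobayashi metric.
The lift must then be extremal, so it comes from a quadratic differential, and it can be studied on a flat surface with one cylinder.
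Our fiber space is the space of projective structures, and the Kobayashi metric is replaced by its projective analogue.
The squeezing becomes sharp at infinity in each fiber, and it forces a certain analytic set to lie over $F$.
The estimates which we use for this are those of Tanigawa \cite{Tan97} and Dumas \cite{Dum06}, \cite{Dum07}, adapted to punctured surfaces.

Section \ref{prelim} collects the results which we quote.
In section \ref{hyperbolic}, we study the real four-manifold $N$ of hyperbolic tori with a symmetric disk, and find that it is invariant under many twist flows.
Section \ref{flat} shows that $N$ and the flex locus have the same laminations at infinity.
Section \ref{large} contains the squeezing argument.
In section \ref{WP}, we combine these to identify $N$ with a lift of $F$ and to show that its second fundamental form vanishes.

\section{Preliminaries}\label{prelim}

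Throughout, $S$ is a torus with three punctures and $T$ is its Teichm\"uller space, of complex dimension $3$.
A curve is an essential, non-peripheral simple closed curve.
All statements concern subsets of $T$, so it does not matter whether the punctures are ordered in $M_{1,3}$.

\subsection{Quadratic differentials and laminations}
For $Y\in T$, let $Q(Y)=T_Y^*T$ be the space of integrable holomorphic quadratic differentials, with norm $\|q\|=\int_Y|q|$.
Let $\ML$ be the space of compactly supported measured laminations, identified with measured foliations, and let $i$ be the intersection number.
The horizontal and vertical foliations of $q$ are written $\hor(q)$ and $\ver(q)=\hor(-q)$.

\begin{theorem}[\cite{HM79}, \cite{GM91}]\label{HM}\mbox{}
\begin{enumerate}
\item For $Y\in T$ and $\lambda\in\ML$ there is a unique $q_\lambda(Y)\in Q(Y)$ with horizontal foliation $\lambda$.
This defines a homeomorphism $T\times\ML\to T^*T$, and $\|q_\lambda(Y)\|$ is the extremal length $\Ext_Y(\lambda)$.
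\item The map $q\mapsto(\hor(q),\ver(q))$ is a homeomorphism from the space of non-zero differentials onto the open set of filling pairs, and $i(\hor(q),\ver(q))=\|q\|$.
\item We have $i(\lambda,\mu)^2\le\Ext_Y(\lambda)\Ext_Y(\mu)$.
If $i(\lambda,\mu)=\Ext_Y(\lambda)=\Ext_Y(\mu)=1$, then $\mu=\ver(q_\lambda(Y))$.
\end{enumerate}
\end{theorem}

By testing against $\nu=\ver(q_\lambda(Y))$, we see that
\begin{equation}\label{dual}
\text{if } i(\lambda,\nu)^2\le a\Ext_Y(\nu)\text{ for all }\nu\in\ML,\text{ then }\Ext_Y(\lambda)\le a.
\end{equation}

We call $\lambda\ne0$ {\it uniquely ergodic} if $i(\lambda,\mu)=0$ holds only for multiples $\mu$ of $\lambda$.
Such a lamination crosses every curve.
By Kerckhoff, Masur and Smillie \cite{KMS86}, if $q\neq0$, then $\hor(e^{it}q)$ is uniquely ergodic for almost every $t\in\R$.

\subsection{Hyperbolic lengths}
Let $\ell_X:\ML\to\R$ be the hyperbolic length function of $X\in T$.
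Given $X_n\in T$ and $s_n\to\infty$, we write $X_n/s_n\to\mu$ if $\ell_{X_n}/s_n$ converges to $i(\mu,\cdot)$ locally uniformly on $\ML$.
If all $X_n$ lie in a subset $N$, we call $\mu$ a {\it limit of $N$}.

A pants decomposition gives Fenchel--Nielsen coordinates $T\cong(\R_+\times\R)^3$ and Dehn--Thurston coordinates $\ML\cong(\R^2/\pm1)^3$; see \cite{PH92}.
We use two facts on the Thurston compactification.
See \cite[Expos\'e 8]{FLP79}, and \cite{Wal14} for the uniformity of the convergence.

\begin{theorem}\label{compactification}
Let $X_n\in T$ and $s_n\to\infty$.
\begin{enumerate}
\item If $\ell_{X_n}(\delta)/s_n$ is bounded for each curve $\delta$, then $X_n/s_n\to\mu$ along a subsequence, for some $\mu\in\ML$.
\item The twist coordinates can be normalized so that the following holds.
Let $\mu$ cross every pants curve.
If the Fenchel--Nielsen coordinates of $X_n$, divided by $s_n$, tend to the Dehn--Thurston coordinates of $\mu$, then $X_n/s_n\to\mu$.
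\end{enumerate}
\end{theorem}

\subsection{Projective structures}
Let $\sigma(Y)$ be the Fuchsian projective structure on $Y$.
The projective structures $\sigma(Y)+\phi$, with Schwarzian derivative $\phi\in Q(Y)$, form a holomorphic affine bundle $p:\PP\to T$ modelled on $T^*T$.
The section $\sigma$ is not holomorphic.

\begin{theorem}[\cite{ZT88}, \cite{McM00}]\label{ZT}
There is a constant $C_0\ne0$ such that $\bar\partial_{\bar\xi}\,\sigma=C_0\langle\,\cdot\,,\xi\rangle_{WP}$ in $Q(Y)$ for all $\xi\in T_YT$.
\end{theorem}

\begin{theorem}[see \cite{Luo93}]\label{holonomy}
The holonomy of a point of $\PP$ is irreducible and is parabolic at the punctures.
The holonomy map is a local biholomorphism from $\PP$ to the space of conjugacy classes of such representations in ${\rm PSL}(2,\C)$.
\end{theorem}

\begin{definition}[Thurston metric]
The Thurston metric of a projective surface is defined like the infinitesimal Kobayashi metric, using only projective immersions of the unit disk.
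We denote its area form by $\theta$.
\end{definition}

Grafting $X$ along a curve $\delta$ with weight $t$ inserts a flat cylinder of height $t$ along the geodesic $\delta$.
The holonomy of the resulting projective structure $\Gr(t\delta,X)$ is obtained by continuing the twist flow along $\delta$ analytically to imaginary time.
The next theorem is due to Thurston.
See \cite{KT92}, \cite{KP94}, \cite{Tan97}, and \cite{McM98} for surfaces with cusps.

\begin{theorem}\label{grafting}
Grafting extends to a homeomorphism $\Gr:\ML\times T\to\PP$ with $\Gr(0,X)=\sigma(X)$.
The Thurston metric of $\Gr(\lambda,X)$ has area $\ell_X(\lambda)+6\pi$.
In this metric, every loop homotopic to a curve $\delta$ has length at least $\max\{\ell_X(\delta),i(\lambda,\delta)\}$.
\end{theorem}

\subsection{The flex locus}
We write a point of $M_{1,3}$ as a pair $(A,P)$ of a compact torus and a set of three points.
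A point $x$ is cocritical for a map $\pi:A\to\mathbb P^1$ of degree three if the fiber through $x$ is a divisor $x+2x'$.

\begin{definition}[Flex locus]
The flex locus $F$ consists of those $(A,P)$ which admit a map $\pi:A\to\mathbb P^1$ of degree three such that $P$ is linearly equivalent to a fiber of $\pi$ and all points of $P$ are cocritical.
A {\it lift} $\tF$ is an irreducible component of the preimage of $F$ in $T$.
For $Y\in\tF$, let $Q_F(Y)$ consist of $0$ and of the differentials in $Q(Y)$ whose Teichm\"uller disks lie in $\tF$.
\end{definition}

\begin{theorem}[\cite{MMW17}; see also \cite{Wri20}]\label{MMW}
The flex locus is an irreducible algebraic surface which does not arise from a covering construction.
Each lift $\tF$ is a closed complex submanifold of $T$ containing the Teichm\"uller disk through any two of its points.
Over a dense open subset of $\tF$, the sets $Q_F(Y)$ form a holomorphic vector bundle of rank two.
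\end{theorem}

The non-zero elements of this bundle are the differentials with divisor $\pi^{-1}(z)-P$, where $z\in\mathbb P^1$.

\section{Hyperbolic tori with a symmetric disk}\label{hyperbolic}

This section does not involve the flex locus.
We define a submanifold of $T$ by a symmetry of one subsurface, and show that infinitely many other subsurfaces are then symmetric too.

\begin{definition}[Triangles]
A triangle $\Delta$ is an embedded closed disk in the torus, with the three punctures as its vertices.
We write $D$ for its regular neighborhood and put $\gamma(\Delta)=\partial D$.
For an arc $e$ joining two distinct punctures, let $\hat e$ be the boundary of a regular neighborhood of $e$.
If $e_1,e_2,e_3$ are the sides of $\Delta$, we set
\begin{align*}
N(\Delta)&=\{X\in T:\ell_X(\hat e_1)=\ell_X(\hat e_2)=\ell_X(\hat e_3)\},\\
L(\Delta)&=\{\lambda\in\ML:i(\lambda,\hat e_1)=i(\lambda,\hat e_2)=i(\lambda,\hat e_3)\}.
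\end{align*}
\end{definition}

For a curve $\delta$ and an arc $e$ as above, define functions on $T$ by
\[
|\delta|=2\cosh\frac{\ell_X(\delta)}2,\qquad |e|=2\cosh\frac{\ell_X(\hat e)}4 .
\]
Both are greater than $2$.
Write $\langle u,v\rangle=\det(u,v)$ and $U_v(u)=u+\langle u,v\rangle v$.
Then
\begin{equation}\label{traces}
\tr(GU_v)=\tr G+\langle Gv,v\rangle,\qquad \tr(U_vU_w)=2-\langle v,w\rangle^2 .
\end{equation}
In the Fuchsian group of $X$, the stabilizer of a parabolic fixed point is generated by $\pm U_v$ for a real vector $v$, unique up to sign.
If a lift of $e$ has endpoints with vectors $v$ and $w$, then \eqref{traces} gives $|e|=|\langle v,w\rangle|$.
So $|e|$ is a lambda length in the sense of Penner \cite{Pen87}.

\begin{lemma}\label{coordinates}
Let $\Delta$ be a triangle and $\gamma=\gamma(\Delta)$.
\begin{enumerate}
\item $N(\Delta)$ is a closed real-analytic submanifold homeomorphic to $\R^4$, and the twist flow along $\gamma$ preserves it.
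\item A lamination lies in $L(\Delta)$ if and only if, apart from leaves parallel to $\gamma$, it meets $D$ in three bands of equal (possibly zero) weight which cut off the three corners of $\Delta$.
The set $L(\Delta)$ is closed and homeomorphic to $\R^4$.
\item Every limit of $N(\Delta)$ lies in $L(\Delta)$.
Every uniquely ergodic element of $L(\Delta)$ is a limit of $N(\Delta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use a pants decomposition $\{\hat e_1,\gamma,\beta\}$, where $\beta$ lies in the one-holed torus $S-D$.

(1) The numbers $|e_j|$ determine the vectors at the vertices of a lift of $\Delta$, up to signs and ${\rm SL}(2,\R)$.
Hence they determine the hyperbolic structure on $D$ with geodesic boundary.
They are therefore equal exactly when the rotation of $\Delta$ is realized by an isometry of $D$.
The quotient is then a disk with one cusp, one cone point of order three, and boundary length $\ell_X(\gamma)/3$.
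There is exactly one such orbifold for each boundary length.
Thus $N(\Delta)$ is a real-analytic graph over the Fenchel--Nielsen coordinates at $\gamma$ and $\beta$.
Twisting along $\gamma$ does not change the $|e_j|$.

(2) We have $i(\lambda,\hat e_j)=2i(\lambda,e_j)$.
If the three numbers $i(\lambda,e_j)$ equal $z$, then in minimal position $\lambda\cap\Delta$ consists of three corner bands of weight $z/2$, and these extend to bands in $D$.
No arc of $\lambda-D$ can be pushed into $D$, since an innermost such arc would close up with a corner arc to a loop around a puncture.
The converse follows from the symmetry of the three bands.
Thus $L(\Delta)$ is a continuous graph over the Dehn--Thurston coordinates at $\gamma$ and $\beta$.

(3) The first assertion is immediate.
Let $\lambda\in L(\Delta)$ be uniquely ergodic.
Take $X_n\in N(\Delta)$ whose coordinates at $\gamma$ and $\beta$ are $n$ times those of $\lambda$.
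If $c$ is the common value of the $|e_j|$, multiplying the three parabolic matrices gives $|\gamma|=c^3-3c^2+2$.
Hence $\ell_{X_n}(\hat e_j)/n\to\frac23i(\lambda,\gamma)>0$.
The twist at $\hat e_1$ is $O(n)$, because the length of $\hat e_2$ is $O(n)$.
By Theorem \ref{compactification}(2), a subsequence of $X_n/n$ converges to a lamination with the same coordinates as $\lambda$ at $\gamma$ and $\beta$.
This lamination lies in $L(\Delta)$, so it is $\lambda$.
\end{proof}

We now use the model $S=(\R^2-\Z^2)/(3\Z\times\Z)$.
Let $\alpha$, $\alpha'$, $\beta$ be the vertical curves with first coordinate $-\frac12$, $\frac12$, $\frac32$.
For $k\in\Z$, let $d_k$ be the segment from $(-1,0)$ to $(0,k)$, and let $d_k'$ be the segment from $(1,0)$ to $(0,k)$.
Let $e$ be the broken segment from $(-1,0)$ through $(0,\frac12)$ to $(1,0)$.
The arcs $d_1,d_1',e$ bound a triangle $\Delta$.

\begin{definition}[Frames]
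A frame is the image of $(\beta,\alpha,\alpha',\Delta)$ under a homeomorphism of $S$, which may reverse the orientation.
\end{definition}

Exchanging $\alpha$ and $\alpha'$ in a frame gives a frame.
Any triangle and any non-separating curve disjoint from it are part of a frame.
We put
\[
b=|\beta|,\quad x=|\alpha|,\quad y=|\alpha'|,\quad c=|e|,\quad a_k=|d_k|,\quad a_k'=|d_k'| .
\]

\begin{lemma}\label{identities}
The following identities hold on $T$:
\begin{align}
a_1+a_{-1}&=xa_0,\qquad a_1'+a_{-1}'=ya_0',\label{I1}\\
xa_0a_1&=a_0^2+a_1^2+(x+y)(x+b),\label{I2}\\
ya_0'a_1'&=a_0'^2+a_1'^2+(x+y)(y+b),\label{I3}\\
(x+y)c&=a_0a_1'+a_0'a_1.\label{I4}
\end{align}
\end{lemma}

\begin{proof}
Normalize the holonomy of $\alpha$ to be $G={\rm diag}(s,s^{-1})$ with $s>1$.
Let $v,w$ be the vectors at the ends of a lift of $d_0$ crossing the axis of $G$, with $v$ over the puncture $(-1,0)$.
After replacing $G$ by a conjugate of its inverse if necessary, $a_k=|\langle v,G^kw\rangle|$.

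Recall that $\tr G_1\,\tr G_2\,\tr(G_1G_2)<0$ when $G_1$, $G_2$, $G_1G_2$ represent the boundary loops of a hyperbolic pair of pants.
We apply this and \eqref{traces} to the two pairs of pants adjacent to $\alpha$, and obtain
\[
|\langle Gv,v\rangle|=x+b,\qquad|\langle Gw,w\rangle|=x+y .
\]
Here $\langle Gv,v\rangle=(s-s^{-1})v_1v_2$, and similarly for $w$.
The products $v_1v_2$ and $w_1w_2$ have opposite signs, because the two fixed points lie on opposite sides of the axis.
Therefore
\[
a_k=k_+s^k+k_-s^{-k},\qquad k_\pm>0,\qquad k_+k_-(s-s^{-1})^2=(x+y)(x+b).
\]
This gives $a_1+a_{-1}=xa_0$ and $a_1a_{-1}=a_0^2+(x+y)(x+b)$, and hence \eqref{I2}.
The identities for $a_k'$ follow by symmetry.

Finally, \eqref{I4} is the Ptolemy relation for the quadrilateral with vertices $(-1,0)$, $(0,0)$, $(1,0)$, $(0,1)$.
Its diagonals have lambda lengths $c$ and $|\langle Gw,w\rangle|=x+y$.
\end{proof}

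The next proposition is the source of the whole phenomenon.
Let $\Delta^*$ be the reflection of $\Delta$ in the horizontal axis, and let $c^*$ be the function attached to the reflection of $e$.
Then $(\beta,\alpha,\alpha',\Delta^*)$ is a frame.

\begin{proposition}\label{mirror}
We have $N(\Delta^*)=N(\Delta)$.
On this set,
\begin{align}
xyc&=x^2+y^2+c^2+xy+b(x+y),\label{cubic}\\
cc^*&=x^2+y^2+xy+b(x+y).\label{move1}
\end{align}
\end{proposition}

\begin{proof}
We claim that $N(\Delta)$ is defined by the equations
\begin{equation}\label{hidden}
a_0=y,\qquad a_0'=x,\qquad a_1=a_1' .
\end{equation}
These equations imply $c=a_1=a_1'$ by \eqref{I4}.
Conversely, suppose that $c=a_1=a_1'$.
By \eqref{I4} we can write $a_0=y+d$ and $a_0'=x-d$.
Subtracting \eqref{I3} from \eqref{I2} gives
\[
cd(x+y)=2d(x+y).
\]
Since $c>2$, we get $d=0$, and the claim follows.

In the same way, $N(\Delta^*)$ is defined by $a_0=y$, $a_0'=x$ and $a_{-1}=a_{-1}'$.
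When the first two equations hold, \eqref{I1} reads $a_{-1}=xy-a_1$ and $a_{-1}'=xy-a_1'$.
So the two sets coincide, and $c^*=xy-c$ on them.
Now \eqref{cubic} is \eqref{I2}, and \eqref{move1} follows.
\end{proof}

\begin{lemma}\label{second}
There is a frame $(\beta,\alpha,\alpha'',\Delta)$ such that $y^*=|\alpha''|$ satisfies
\begin{equation}\label{move2}
yy^*=x^2+c^2+bx\quad\text{on }N(\Delta).
\end{equation}
\end{lemma}

\begin{proof}
Let $I$ be the horizontal segment from $(-\frac32,0)\in\beta$ to the vertex $(-1,0)$.
The curve $\alpha$ is a boundary component of a regular neighborhood of $\beta\cup I$.
We may redraw $\Delta$ as a small triangle which is symmetric about the line through $I$.
The reflection in this line is an orientation reversing homeomorphism $r$ of $S$ which preserves $\beta$, $\alpha$ and $\Delta$.
Put $\alpha''=r(\alpha')$.

On $N(\Delta)$, both $y$ and $y^*$ solve the quadratic equation \eqref{cubic}, with the same $b,x,c$.
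They are real-analytic functions on a connected manifold.
Hence either \eqref{move2} holds, or $y^*=y$ identically.

Suppose the latter.
By \eqref{hidden}, the numbers $b,x,y,c$ determine $a_1/a_0$ and $a_1'/a_0'$.
These ratios determine the twists at $\alpha$ and $\alpha'$, so $b,x,y,c$ determine the marked hyperbolic structure on $S-\beta$.
Thus $r$ fixes this structure for every $X\in N(\Delta)$.
The Dehn twist $\tau$ along $\gamma(\Delta)$ preserves $N(\Delta)$, so $r^{-1}\tau^{-1}r\tau=\tau^2$ fixes it as well.
This is impossible, since $\tau$ has infinite order on $S-\beta$.
\end{proof}

Equation \eqref{cubic} is of Markov type, and the two moves allow a descent like that for Markov triples.

\begin{proposition}\label{descent}
Let $\lambda\in L(\Delta)$ be uniquely ergodic.
There are triangles $\Delta_n$ with $N(\Delta_n)=N(\Delta)$ and numbers $t_n>0$ such that $t_n\gamma(\Delta_n)\to\lambda$.
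\end{proposition}

\begin{proof}
We first find a triangle $\Delta^*$ with $N(\Delta^*)=N(\Delta)$ and
\begin{equation}\label{decrease}
i(\lambda,\gamma(\Delta^*))<i(\lambda,\gamma(\Delta)).
\end{equation}
Put $\bar c=i(\lambda,e_j)=\frac13i(\lambda,\gamma(\Delta))$.
In the one-holed torus $S-D$, the lamination $\lambda$ consists of at most three bands of arcs, of total weight $\frac32\bar c$.
The curve $\beta$ in $S-D$ which misses the heaviest band crosses each of the others once.
Hence $\bar b=i(\lambda,\beta)\le\bar c$.
Choose a frame $(\beta,\alpha,\alpha',\Delta)$ and put $\bar x=i(\lambda,\alpha)$, $\bar y=i(\lambda,\alpha')$.
All these numbers are positive, and we may assume that $\bar x\le\bar y$.

By Lemma \ref{coordinates}(3), we have $X_n/s_n\to\lambda$ with $X_n\in N(\Delta)$.
Then $2\log x(X_n)/s_n\to\bar x$, and likewise for the other variables.
So \eqref{cubic}, \eqref{move1} and \eqref{move2} give, with the evident notation,
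\begin{align*}
\bar x+\bar y+\bar c&=\max\{2\bar y,\,2\bar c,\,\bar b+\bar y\},\\
\bar c+\bar c^*&=\max\{2\bar y,\,\bar b+\bar y\},\\
\bar y+\bar y^*&=\max\{2\bar x,\,2\bar c\}.
\end{align*}
In the last line we used $\bar b\le\bar c$.

If $\bar y\ge\bar c$, the first line gives $\bar y=\bar x+\bar c$, and the third gives $\bar y^*=|\bar x-\bar c|$.
We then pass to the frame of Lemma \ref{second}.
If $\bar x\geq\bar c$, this lowers $\bar x+\bar y$ by $2\bar c$.
If $\bar x<\bar c$, it makes both numbers smaller than $\bar c$.
After finitely many steps, reordering $\alpha,\alpha'$ when needed, we have $\bar x\le\bar y<\bar c$.
Now the second line gives $\bar c^*<\bar c$.
As $\lambda$ is a limit of $N(\Delta^*)$, it lies in $L(\Delta^*)$, and $i(\lambda,\gamma(\Delta^*))=3\bar c^*$.
This proves \eqref{decrease}.

By iteration we get triangles $\Delta_n$ with $N(\Delta_n)=N(\Delta)$ for which $i(\lambda,\gamma(\Delta_n))$ strictly decreases.
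The curves $\gamma(\Delta_n)$ are distinct, so along a subsequence $t_n\gamma(\Delta_n)\to\mu\ne0$ with $t_n\to0$.
Then $i(\lambda,\mu)=0$, and $\mu$ is a multiple of $\lambda$.
\end{proof}

\section{Flat surfaces over the flex locus}\label{flat}

In this section, we determine the foliations of the differentials in $Q_F$.
The first lemma is a general property of totally geodesic submanifolds, and we include a proof for convenience.

\begin{lemma}\label{product}
Let $\tF$ be a lift of $F$.
\begin{enumerate}
\item The set $L_F=\hor(Q_F(Y))$ does not depend on $Y\in\tF$.
It is a closed cone in which uniquely ergodic laminations are dense.
Both $L_F$ and $\tF$ are homeomorphic to $\R^4$.
\item Let $Y\in T$ and $0\ne q\in Q(Y)$.
If $\hor(q)$ and $\ver(q)$ lie in $L_F$, then $Y\in\tF$ and $q\in Q_F(Y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The set $Q_F(Y)$ is a closed complex cone.
So $\hor(Q_F(Y))$ is closed, and its uniquely ergodic elements are dense.
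Let $\lambda$ be one of them, and let $Y_t\in\tF$ be the ray from $Y$ along which $\Ext_{Y_t}(\lambda)\to0$.
For $Y'\in\tF$, the geodesic from $Y'$ to $Y_t$ is given by some $q_t\in Q_F(Y')$ with $\|q_t\|=1$ and $\Ext_{Y_t}(\hor(q_t))\le1$.
By Theorem \ref{HM}(3), $i(\lambda,\hor(q_t))\to0$.
Hence the horizontal foliation of an accumulation point of $q_t$ is a multiple of $\lambda$.
This proves the independence of $Y$.
For generic $Y$ we have $Q_F(Y)\cong\C^2$.
This space is homeomorphic to $L_F$ by Theorem \ref{HM}(1), and to $\tF$ by Teichm\"uller's theorem.

(2) Suppose first that $\lambda=\hor(q)$ is uniquely ergodic.
The map $Y'\mapsto\ver(q_\lambda(Y'))$ is a homeomorphism from $T$ onto $\ML-\R_{\ge0}\lambda$.
By (1), it sends $\tF$ onto a closed subset of the connected four-manifold $L_F-\R_{\ge0}\lambda$.
By invariance of domain this subset is also open, so it contains $\ver(q)$.
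This gives the assertion.
The general case follows by approximating $\hor(q)$ within $L_F$ and using Theorem \ref{HM}(2).
\end{proof}

\begin{proposition}\label{same}
There are a lift $\tF$ and a triangle $\Delta$ such that $L_F=L(\Delta)$.
\end{proposition}

\begin{proof}
We begin by constructing points of $F$ at which the three punctures nearly collide.
Embed $A=\C/(\Z+\Z\tau)$ as a Weierstrass cubic, so that $u=0$ is a flex.
In suitable coordinates on the dual plane, the tangent line at $u$ is $[1:u^2+O(u^3):u^3+O(u^4)]$.
Take the determinant of these vectors at $u_1,u_2,u_3$ and divide it by the Vandermonde determinant.
The quotient is a symmetric holomorphic function of the form
\[
E_2+(\text{terms of degree at least $3$ in the }u_j),
\]
where $E_k$ is the $k$-th elementary symmetric function.
We set $E_1=0$ and $E_3=t^3$.
By the implicit function theorem, the quotient vanishes for some $E_2=O(t^3)$ depending holomorphically on $(\tau,t)$.
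For small $t\neq0$ we obtain points
\[
u_j=te^{2\pi ij/3}(1+O(t))\qquad(j=1,2,3)
\]
with sum zero, whose tangent lines pass through one point.
This point is not on $A$, because the tangent at $u_j$ meets $A$ only at $u_j$ and $-2u_j$.
The projection from it has degree three, and $P=\{-2u_1,-2u_2,-2u_3\}$ is a line section consisting of cocritical points.
Hence $(A,P)\in F$.

Write $t=e^{2\pi i\zeta}$.
The family lifts to a holomorphic map $(\tau,\zeta)\mapsto Y(\tau,\zeta)\in T$ on a connected and simply connected domain $\{{\rm Im}\,\zeta>R(\tau)\}$.
Its image is two-dimensional and lies in a lift $\tF$.
Let $\gamma$ be the curve which surrounds $P$.
The translation $\zeta\mapsto\zeta+1$ acts by a Dehn twist along $\gamma$, so this twist preserves $\tF$ and $L_F$.
Iterating it on a uniquely ergodic element of $L_F$, we see that $\gamma\in L_F$.

For $Y\in T$, the flat surface $q_\gamma(Y)$ consists of one cylinder and two metric ribbon graphs: a tree $K_0$ containing the punctures, and a graph $K_1$ of genus one.
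Attaching a half-infinite cylinder to each graph gives a point
\[
\epsilon(Y)=(\epsilon_0(Y),\epsilon_1(Y))\in T_{0,4}\times T_{1,1}.
\]
By Strebel's theorem \cite{Str84}, this point records exactly the two marked graphs up to scale.
The modulus and the twist of the cylinder are the remaining coordinates of $Y$.
So $\epsilon$ is a topological fiber bundle, whose fibers are the Teichm\"uller disks of the differentials $q_\gamma(Y)$.
Since $\gamma\in L_F$, the closed set $\tF$ is a union of fibers, and $\epsilon(\tF)$ is closed.

Let $Y=Y(\tau,\zeta)$ and ${\rm Im}\,\zeta\to\infty$.
The modulus $1/\Ext_Y(\gamma)$ of the cylinder tends to infinity.
So the diameter of $K_0$ tends to zero in the hyperbolic metric of the disk $A-K_1$, and hence also in the Euclidean metric of $A$.
This disk embeds conformally both in the $u$-plane and in the plane underlying $\epsilon_0(Y)$.
By the Koebe distortion theorem, the three marked points in the latter plane become equilateral.
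Also, $A-K_0$ embeds conformally in the torus $\epsilon_1(Y)$.
So in the limit no homology class has greater extremal length on this torus than on $A$, which forces $\epsilon_1(Y)\to\tau$.
These estimates are locally uniform in $\tau$.
Hence there is a single point $o\in T_{0,4}$, lying over the equilateral configuration, with
\[
\epsilon^{-1}(\{o\}\times T_{1,1})\subset\tF .
\]
The left side is a four-manifold which is closed in $T$.
By invariance of domain it equals $\tF$.

The Strebel differential of $o$ is $-u\,du^2/(u^3-1)$, whose graph is a tripod with three legs of equal length.
Let $\Delta$ be the triangle spanned by this tripod, so that $\gamma=\gamma(\Delta)$.
For $Y\in\tF$, the foliation $\ver(q_\gamma(Y))$ meets $D$ in three bands of equal weight, crossing the three legs.
It therefore lies in $L(\Delta)$.
By Lemma \ref{product}(2), every uniquely ergodic element of $L_F$ has this form.
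Thus $L_F\subset L(\Delta)$.
Both sets are closed and homeomorphic to $\R^4$, so they are equal.
\end{proof}

\section{Projective structures with large Schwarzian derivatives}\label{large}

The two lower bounds for lengths in Theorem \ref{grafting} come from two distance decreasing maps, one to $X$ and one to the tree dual to $\lambda$.
We show that they become sharp together as the Schwarzian derivative grows, so that the Thurston metric becomes flat.
For closed surfaces, stronger results are in \cite{Dum06} and \cite{Dum07}.

\begin{lemma}\label{estimates}
Let $\Gr(\lambda,X)=\sigma(Y)+\phi$, and let $a=\ell_X(\lambda)+6\pi$ be the area of its Thurston metric $\theta$.
\begin{enumerate}
\item $\max\{\ell_X(\nu),i(\lambda,\nu)\}^2\le a\Ext_Y(\nu)$ for all $\nu\in\ML$.
\item $\int_Y\bigl(\sqrt\theta-\sqrt{|q_\lambda(Y)|}\bigr)^2\le12\pi$.
\item $|\phi|\le\frac32\theta$ and $a\le C(1+\|\phi\|)$, where $C$ is uniform for $Y$ in a compact set.
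\end{enumerate}
\end{lemma}

\begin{proof}
If $\nu$ is a weighted curve, we integrate the length bound of Theorem \ref{grafting} over the closed horizontal leaves of $q_\nu(Y)$.
This gives
\begin{equation}\label{squeeze}
\max\{\ell_X(\nu),i(\lambda,\nu)\}\le\int_Y\sqrt{\theta\,|q_\nu(Y)|}.
\end{equation}
By continuity, \eqref{squeeze} holds for all $\nu\in\ML$, and (1) follows from the Cauchy--Schwarz inequality.
By \eqref{dual} we have $\|q_\lambda(Y)\|\le a$.
Together with \eqref{squeeze} for $\nu=\lambda$, this bounds the integral in (2) by $2a-2\ell_X(\lambda)=12\pi$.

A projective immersion of the unit disk lifts to a univalent map into the universal cover of $Y$.
The Kraus--Nehari bound for its Schwarzian derivative gives $|\phi|\le\frac32\theta$.
Conversely, let $\rho$ be the hyperbolic area form of $Y$ and $m=1+\sup|\phi|/\rho$.
By Nehari's univalence criterion, the developing map is injective on all hyperbolic disks whose radius is a small fixed multiple of $m^{-1/2}$.
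The Koebe one-quarter theorem provides a round disk in the image of each, and shows that $\theta\le C'm\rho$ with $C'$ universal.
The norms $\sup|\phi|/\rho$ and $\|\phi\|$ are comparable, locally uniformly in $Y$.
Integration now gives (3).
\end{proof}

\begin{proposition}\label{limit}
Let $\Gr(\lambda_n,X_n)=\sigma(Y_n)+\phi_n$, where $Y_n\to Y$ and $\|\phi_n\|\to\infty$.
Put $s_n^2=\ell_{X_n}(\lambda_n)+6\pi$.
Then $s_n\to\infty$, and there are $q\in Q(Y)$ with $\|q\|=1$ and $\kappa\in\C-\{0\}$ such that, along a subsequence,
\[
\lambda_n/s_n\to\hor(q),\qquad X_n/s_n\to\ver(q),\qquad\phi_n/s_n^2\to\kappa q .
\]
\end{proposition}

\begin{proof}
By Lemma \ref{estimates}(3), $s_n^2$ is comparable to $\|\phi_n\|$.
So we may assume that $\phi_n/s_n^2\to\phi\ne0$.
By Lemma \ref{estimates}(1) and Theorem \ref{compactification}(1), we may also assume that $\lambda_n/s_n\to\lambda$ and $X_n/s_n\to\mu$.
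The same lemma and \eqref{dual} give $\Ext_Y(\lambda)\le1$ and $\Ext_Y(\mu)\le1$.
On the other hand,
\[
i(\lambda,\mu)=\lim_{n\to\infty}\ell_{X_n}(\lambda_n)/s_n^2=1 .
\]
Hence equality holds in Theorem \ref{HM}(3).
Thus $q=q_\lambda(Y)$ has norm one and vertical foliation $\mu$.

We have $q_{\lambda_n}(Y_n)/s_n^2\to q$.
By Lemma \ref{estimates}(2) and (3), the positive part of $\sqrt{|\phi_n|}-\sqrt{\frac32|q_{\lambda_n}(Y_n)|}$ is bounded in $L^2$.
Dividing by $s_n$ and passing to the limit, we get $|\phi|\le\frac32|q|$.
So $\phi/q$ is a bounded meromorphic function on a compact torus, and it is a non-zero constant.
\end{proof}

\section{The Weil--Petersson geometry of the flex locus}\label{WP}

We fix $\tF$ and $\Delta$ as in Proposition \ref{same}, and write $N=N(\Delta)$ and $L=L(\Delta)=L_F$.
Our main result is the following.

\begin{theorem}\label{main}
The lift $\tF$ of the flex locus is
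\[
\{X\in T:\ell_X(\hat e_1)=\ell_X(\hat e_2)=\ell_X(\hat e_3)\},
\]
and it contains the Weil--Petersson geodesic through any two of its points.
Consequently, $F\subset M_{1,3}$ is an algebraic surface which is totally geodesic for both the Teichm\"uller and the Weil--Petersson metric, and which does not arise from a covering construction.
\end{theorem}

The proof rests on three lemmas about the set
\[
W=\Gr(L\times N)\subset\PP .
\]
By Theorem \ref{grafting} and Lemma \ref{coordinates}, it is closed and homeomorphic to $\R^8$.

\begin{lemma}\label{analytic}
The set $W$ is a complex-analytic subset of $\PP$ of pure dimension $4$.
\end{lemma}

\begin{proof}
Take a base point inside $\Delta$.
The holonomies around its three vertices have unique unipotent lifts $U_{v_1},U_{v_2},U_{v_3}$, with $v_j\in\C^2-\{0\}$.
By \eqref{traces}, the equations
\begin{equation}\label{complex}
\langle v_1,v_2\rangle^2=\langle v_2,v_3\rangle^2=\langle v_3,v_1\rangle^2
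\end{equation}
define an analytic subset $Z\subset\PP$.
The Fuchsian holonomy of $X$ satisfies them exactly when $X\in N$.

We show that $W\subset Z$.
Let $X\in N$ and $\gamma'=\gamma(\Delta')$, where $N(\Delta')=N$.
The twist flow along $\gamma'$ preserves $N$.
So \eqref{complex} holds for all real times of the flow, and by analytic continuation for all complex times.
Hence $\Gr(t\gamma',X)\in Z$ for $t\geq0$.
By Proposition \ref{descent} and Lemma \ref{product}(1), the laminations $t\gamma'$ accumulate at every point of $L$.
Thus $W\subset Z$.

Next we bound the dimension of $Z$.
A solution of \eqref{complex} either satisfies $v_3=\pm v_1\pm v_2$ or consists of three proportional vectors.
So the solutions form irreducible varieties of dimension $4$, and the product $U=U_{v_1}U_{v_2}U_{v_3}$ is non-constant on each of them.
A representation of $\pi_1(S)$ is obtained by adding two matrices with commutator $\pm U$.
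The fibers of the commutator map of ${\rm SL}(2,\C)$ have dimension $3$, except for the fiber over the identity, which has dimension $4$.
Therefore the representations satisfying \eqref{complex} form a set of dimension at most $7$.
By Theorem \ref{holonomy}, $\dim Z\le4$.
Since $Z$ is given by two equations in a six-fold, it has pure dimension $4$.

The singular set of $Z$ has real dimension at most $6$, so its complement is dense in the eight-manifold $W$.
This complement is closed in the regular part of $Z$, and it is open there by invariance of domain.
Hence $W$ is a union of irreducible components of $Z$.
\end{proof}

\begin{lemma}\label{over}
We have $p(W)=N=\tF$.
If the sequence in Proposition \ref{limit} lies in $W$, then $q\in Q_F(Y)$.
\end{lemma}

\begin{proof}
Consider a sequence in $W$ as in Proposition \ref{limit}.
Then $\hor(q)\in L$ because $L$ is a closed cone, and $\ver(q)\in L$ because it is a limit of $N$.
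By Lemma \ref{product}(2), $Y\in\tF$ and $q\in Q_F(Y)$.

Now let $Y$ be any point of $p(W)$.
The fiber $W\cap p^{-1}(Y)$ is an analytic subset of an affine space, of dimension at least $\dim W-\dim T=1$.
It is therefore unbounded, and it contains a sequence as above.
So $p(W)\subset\tF$.
Since $\Gr(0,X)=\sigma(X)$, we have $N\subset p(W)$.
Finally, $N$ is closed, and it is open in $\tF$ by invariance of domain.
Hence $N=\tF$.
\end{proof}

Let $B\subset N$ be a small ball over which $Q_F$ is a holomorphic vector bundle.
Over $B$, choose a holomorphic section of $\PP$, and a holomorphic frame of $T^*T$ whose first two vectors span $Q_F$.
These give holomorphic coordinates
\[
(Y,z,w)\in B\times\C^2\times\C
\]
on $p^{-1}(B)$, and they identify each $Q_F(Y)$ with $\C^2$.
We set $W_B=W\cap p^{-1}(B)$.

\begin{lemma}\label{planes}
There is a holomorphic function $h$ on $B$ such that $W_B=\{w=h(Y)\}$.
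\end{lemma}

\begin{proof}
By Proposition \ref{limit} and Lemma \ref{over},
\begin{equation}\label{sublinear}
|w|=o(|z|)\quad\text{as }(z,w)\to\infty\text{ in }W_B,
\end{equation}
locally uniformly in $Y$.
So the projection $\Phi=(Y,z):W_B\to B\times\C^2$ is proper, and it is a finite branched covering.
We claim that it has one sheet.
The singular set of $W$ has real codimension at least two, so its complement is connected.
Hence the complex orientation of the regular part extends to an orientation of the manifold $W$, and the number of sheets is the topological degree of $\Phi$.

For $0\le t\le1$, define
\[
\Psi_t:L\times N\to N\times L,\qquad\Psi_t(\lambda,X)=\bigl(p(\Gr(t\lambda,X)),\,\lambda\bigr).
\]
This homotopy is proper.
Indeed, suppose that $\lambda$ and $p(\Gr(t\lambda,X))$ stay in compact sets.
Lemma \ref{estimates}(1) with $\nu=t\lambda$ bounds the area of the Thurston metric.
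The same inequality then bounds $\ell_X(\delta)$ for each curve $\delta$, so $X$ stays in a compact set.
As $\Psi_0$ is a homeomorphism, $\Psi_1$ has degree $\pm1$.
We restrict it over $B$ and use Lemma \ref{product}(1).
It follows that
\[
\Psi:W_B\to B\times\C^2,\qquad\Gr(\lambda,X)\mapsto(Y,q_\lambda(Y)),
\]
is proper of degree $\pm1$, where $Y=p(\Gr(\lambda,X))$.

Put $J(z_1,z_2)=(-\bar z_2,\bar z_1)$, and consider the homotopy
\[
H_t=\bigl(Y,\ (1-t)z+tJq_\lambda(Y)\bigr):W_B\to B\times\C^2 .
\]
Take a sequence which leaves every compact subset of $W_B$ while $Y$ converges in $B$.
By Proposition \ref{limit}, the second component of $H_t$, divided by $s_n^2$, has a subsequence converging to $(1-t)\kappa q+tJq$.
This is non-zero for every $t$, since $q$ and $Jq$ are linearly independent over $\C$.
So the homotopy is proper.
We have $H_0=\Phi$, and $H_1$ is $\Psi$ followed by a homeomorphism.
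The claim follows.

Thus $W_B$ is the graph of a holomorphic function $w=h(Y,z)$.
By \eqref{sublinear} and Liouville's theorem, $h$ does not depend on $z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The equality $\tF=N$ is Lemma \ref{over}.
For $Y\in B$, the Fuchsian structure $\sigma(Y)$ lies in $W_B$.
By Lemma \ref{planes}, its $w$-coordinate is holomorphic on $B$.
Hence $\bar\partial_{\bar\xi}\,\sigma\in Q_F(Y)$ for every $\xi\in T_YN$.
By Theorem \ref{ZT} and a comparison of dimensions,
\[
Q_F(Y)=\{\langle\,\cdot\,,\xi\rangle_{WP}:\xi\in T_YN\}.
\]
So the Weil--Petersson orthogonal complement of $T_YN$ is the annihilator of $Q_F(Y)$, and it varies holomorphically over $B$.

Along $B$, the tangent bundle of $T$ is thus the orthogonal sum of two holomorphic subbundles, and the Chern connection preserves each of them.
The Weil--Petersson metric is K\"ahler, so this is the Levi-Civita connection.
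Therefore the second fundamental form of $N$ vanishes on $B$.
The balls $B$ cover a dense subset of $N$, so it vanishes everywhere.

Fix $Y\in N$.
By Wolpert \cite{Wol87}, the Weil--Petersson exponential map at $Y$ is a homeomorphism from its domain $\mathcal E$ onto $T$.
Since $N$ is closed and its second fundamental form vanishes, $N$ contains $\exp_Y(\mathcal E\cap T_YN)$.
This set is both open and closed in $N$, so it equals $N$.
Hence the geodesic through $Y$ and any other point of $N$ lies in $N$.

All lifts of $F$ are translates of $\tF$ under the mapping class group.
The remaining assertions follow from Theorem \ref{MMW}.
\end{proof}

\begin{thebibliography}{EMMW20}

\bibitem[Dum06]{Dum06}
D.~Dumas.
\newblock Grafting, pruning, and the antipodal map on measured laminations.
\newblock {\em J. Differential Geom.}, 74:93--118, 2006.

\bibitem[Dum07]{Dum07}
D.~Dumas.
\newblock The Schwarzian derivative and measured laminations on Riemann surfaces.
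\newblock {\em Duke Math. J.}, 140:203--243, 2007.

\bibitem[EMMW20]{EMMW20}
A.~Eskin, C.~T. McMullen, R.~E. Mukamel, and A.~Wright.
\newblock Billiards, quadrilaterals and moduli spaces.
\newblock {\em J. Amer. Math. Soc.}, 33:1039--1086, 2020.

\bibitem[FLP79]{FLP79}
A.~Fathi, F.~Laudenbach, and V.~Po\'enaru.
\newblock {\em Travaux de Thurston sur les surfaces}.
\newblock Ast\'erisque 66--67, 1979.

\bibitem[GM91]{GM91}
F.~P. Gardiner and H.~Masur.
\newblock Extremal length geometry of Teichm\"uller space.
\newblock {\em Complex Variables Theory Appl.}, 16:209--237, 1991.

\bibitem[HM79]{HM79}
J.~Hubbard and H.~Masur.
\newblock Quadratic differentials and foliations.
\newblock {\em Acta Math.}, 142:221--274, 1979.

\bibitem[HZ26]{HZ26}
T.~Hu and K.~Zuo.
\newblock Finiteness of algebraic Weil--Petersson totally geodesic curves in pointed moduli spaces.
\newblock arXiv:2610.35086, 2026.

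\bibitem[Jia26]{Jia26}
L.~Jia.
\newblock Totally geodesic submanifolds of Teichm\"uller space in complex dimension at least three.
\newblock arXiv:2609.15602, 2026.

\bibitem[KMS86]{KMS86}
S.~Kerckhoff, H.~Masur, and J.~Smillie.
\newblock Ergodicity of billiard flows and quadratic differentials.
\newblock {\em Ann. of Math.}, 124:293--311, 1986.

\bibitem[KP94]{KP94}
R.~S. Kulkarni and U.~Pinkall.
\newblock A canonical metric for M\"obius structures and its applications.
\newblock {\em Math. Z.}, 216:89--129, 1994.

\bibitem[KT92]{KT92}
Y.~Kamishima and S.~P. Tan.
\newblock Deformation spaces on geometric structures.
\newblock In {\em Aspects of low-dimensional manifolds}, Adv. Stud. Pure Math. 20, pages 263--299, 1992.

\bibitem[Luo93]{Luo93}
F.~Luo.
\newblock Monodromy groups of projective structures on punctured surfaces.
\newblock {\em Invent. Math.}, 111:541--555, 1993.

\bibitem[McM98]{McM98}
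C.~T. McMullen.
\newblock Complex earthquakes and Teichm\"uller theory.
\newblock {\em J. Amer. Math. Soc.}, 11:283--320, 1998.

\bibitem[McM00]{McM00}
C.~T. McMullen.
\newblock The moduli space of Riemann surfaces is K\"ahler hyperbolic.
\newblock {\em Ann. of Math.}, 151:327--357, 2000.

\bibitem[MMW17]{MMW17}
C.~T. McMullen, R.~E. Mukamel, and A.~Wright.
\newblock Cubic curves and totally geodesic subvarieties of moduli space.
\newblock {\em Ann. of Math.}, 185:957--990, 2017.

\bibitem[Pen87]{Pen87}
R.~C. Penner.
\newblock The decorated Teichm\"uller space of punctured surfaces.
\newblock {\em Comm. Math. Phys.}, 113:299--339, 1987.

\bibitem[PH92]{PH92}
R.~C. Penner and J.~L. Harer.
\newblock {\em Combinatorics of Train Tracks}.
\newblock Ann. of Math. Studies 125, Princeton Univ. Press, 1992.

\bibitem[Ser25]{Ser25}
C.~A. Serv\'an.
\newblock Local rigidity of covering constructions and Weil--Petersson subvarieties of the moduli space of curves.
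\newblock arXiv:2509.25523, 2025.

\bibitem[Shi12]{Shi12}
Y.~Shinomiya.
\newblock Veech holomorphic families of Riemann surfaces, holomorphic sections, and Diophantine problems.
\newblock arXiv:1202.5002, 2012.

\bibitem[Str84]{Str84}
K.~Strebel.
\newblock {\em Quadratic Differentials}.
\newblock Springer-Verlag, Berlin, 1984.

\bibitem[Tan97]{Tan97}
H.~Tanigawa.
\newblock Grafting, harmonic maps and projective structures on surfaces.
\newblock {\em J. Differential Geom.}, 47:399--419, 1997.

\bibitem[Vee89]{Vee89}
W.~Veech.
\newblock Teichm\"uller curves in moduli space, Eisenstein series and an application to triangular billiards.
\newblock {\em Invent. Math.}, 97:553--583, 1989.

\bibitem[Wal14]{Wal14}
C.~Walsh.
\newblock The horoboundary and isometry group of Thurston's Lipschitz metric.
\newblock In {\em Handbook of Teichm\"uller Theory, Vol. IV}, pages 327--353. Eur. Math. Soc., 2014.

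\bibitem[Wol87]{Wol87}
S.~A. Wolpert.
\newblock Geodesic length functions and the Nielsen problem.
\newblock {\em J. Differential Geom.}, 25:275--296, 1987.

\bibitem[Wri20]{Wri20}
A.~Wright.
\newblock Totally geodesic submanifolds of Teichm\"uller space.
\newblock {\em J. Differential Geom.}, 115:565--575, 2020.

\bibitem[ZT88]{ZT88}
P.~G. Zograf and L.~A. Takhtadzhyan.
\newblock On uniformization of Riemann surfaces and the Weil--Petersson metric on Teichm\"uller and Schottky spaces.
\newblock {\em Math. USSR-Sb.}, 60:297--313, 1988.

\end{thebibliography}

\end{document}
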